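\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tot}[1]{\langle #1\rangle}

\newtheorem{thm}{\sc Theorem}
\newtheorem{cor}{\sc Corollary}
\newtheorem{prop}{\sc Proposition}
\newtheorem{lem}{\sc Lemma}

\title{A middle-dimensional non-squeezing theorem for polydisks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

Equip $\C^n$ with its standard symplectic form $\Omega$ and consider the polydisks
\[
P(a)=P(a_1,\dots,a_n)=\{\zeta\in\C^n \mid \pi|\zeta_j|^2<a_j \mbox{ for all } j\},
\]
whose areas will always be listed in non-decreasing order. A symplectic embedding of $P(a)$ into $P(b)$ forces $a_1\le b_1$, by Gromov's theorem \cite{gro85}, and $a_1\cdots a_n\le b_1\cdots b_n$. Guth \cite{gut08} discovered that these two conditions are also sufficient, up to a constant depending on $n$. In particular, there are no intermediate symplectic capacities (see also \cite{pv15}).

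Abbondandolo and Matveyev \cite{am11} looked for middle-dimensional rigidity in the $2k$-dimensional shadows of symplectic balls. They showed that linear symplectic maps cannot decrease the volume of these shadows, while nonlinear ones can, and they asked where rigidity ends. It is now known to persist for embeddings which are smoothly close to linear ones \cite{abhs18,ab23}.

In this article we show that there is a middle-dimensional rigidity which holds for \emph{all} symplectic embeddings. Guth's construction squeezes a large factor of a polydisk by using spare room around a smaller factor. We prove that the spare room is indispensable, however small that factor may be, and we find the sharp threshold.

\begin{thm}
Let $1\le k\le n$, and assume that $P(a_1,\dots,a_n)$ embeds symplectically into $P(b_1,\dots,b_k)\times\C^{n-k}$. If
\begin{equation}
\label{slack}
\sum_{i=1}^s (b_i-a_i)<\frac{b_s}{2}\qquad\mbox{for } s=1,\dots,k-1,
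\end{equation}
then $b_k\ge a_k$.
\end{thm}

Nothing is assumed about the ratios of the $a_i$. For instance, (\ref{slack}) holds if $b_i\le(2-\delta)a_i$ for $i<k$ and the ratios $a_{i+1}/a_i$ are large enough in terms of $\delta$. Non-squeezing then holds on $k$ widely separated scales at once.

The case $k=1$ follows from Gromov's theorem. For $k=2$ the hypothesis reads $b_1<2a_1$. This threshold was found by Hind and Kerman \cite{hk14}, and the sharp bound on $b_2$ for stabilized four-dimensional polydisks is due to Irvine \cite{irv19}. For $3\le k<n$ we know of no earlier obstruction which detects $a_k$ when it is much larger than $a_{k-1}$.

Each of the inequalities (\ref{slack}) is needed, and in none of them can the constant $1/2$ be increased. This is a direct consequence of the embeddings of Guth and Hind--Kerman:

\begin{thm}
Let $1\le s<k<n$ and $\delta>0$. There are symplectic embeddings of polydisks $P(a_1,\dots,a_n)$ into $P(b_1,\dots,b_k)\times\C^{n-k}$ with $b_k/a_k$ arbitrarily small, such that (\ref{slack}) holds at every index other than $s$, and $\sum_{i\le s}(b_i-a_i)<(1/2+\delta)b_s$.
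\end{thm}

Theorem 1 yields an inequality between middle-dimensional volumes. To squeeze the $2k$-dimensional volume, one must expand a lower-dimensional one by a universal factor.

\begin{cor}
\label{volumes}
Assume that $P(a_1,\dots,a_n)$ embeds symplectically into $P(b_1,\dots,b_k)\times\C^{n-k}$, and that $b_1\cdots b_s<\sqrt e\,a_1\cdots a_s$ for every $s<k$. Then $b_i\ge a_i$ for all $i\le k$, and hence
\[
\vol_{2k}\,P(b_1,\dots,b_k)\ge\vol_{2k}\,P(a_1,\dots,a_k).
\]
For $1<k<n$, this is false if $\sqrt e$ is replaced by a number larger than $2$.
\end{cor}

It also determines the local geometry of the space of polydisks. The coarse symplectic Banach--Mazur distance $d(P(a),P(b))$ is the infimum of the numbers $\log\lambda$ such that $P(a)$ embeds into $P(\lambda b)$ and $P(b)$ embeds into $P(\lambda a)$. By Guth's theorem, on a large scale this distance sees only two parameters. On a small scale, which does not depend on the polydisks, it sees all $n$ of them.

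\begin{cor}
\label{distance}
If $d(P(a),P(b))<1/(4n)$, then $d(P(a),P(b))=\max_i|\log(a_i/b_i)|$.
\end{cor}

This is a stable form of the classification of open polydisks by Floer, Hofer and Wysocki \cite{fhw94}.

The proof of Theorem 1 has two parts. We first associate with the embedding a Laurent series $W$, a corrected count of holomorphic disks on a small Lagrangian torus. The source of the embedding restricts the monomials of $W$, and the target determines the constant term of $e^W$. This part rests on two published results: Fukaya's cyclic $A_\infty$ algebra \cite{fuk10} and the cyclic formality theorem of Willwacher and Calaque \cite{wc12}. We then show that no such series exists when $b_k<a_k$, by removing its variables one at a time with the method of stationary phase.

The invariance of constant terms is familiar from mutations of Laurent polynomials \cite{acgk12}, and Tonkonog \cite{ton18} identified them with quantum periods in the case of monotone tori. Our tori are not monotone, and formality is what deals with the disks of negative Maslov index. Higher algebraic structures have been used before to obstruct embeddings, notably by Siegel \cite{sie22}.

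\section{The potential of an embedding}

For $v\in\Z^n$, we write $v=v^+-v^-$ for the decomposition into positive and negative parts, and $\tot{v}=v_1+\dots+v_n$. We use formal variables $q_1,\dots,q_n,z_1,\dots,z_n$, and $\CT$ denotes the part of a series which does not depend on $z$. We set
\[
I(y)=\sum_{m\ge0}\frac{y^m}{(m!)^2},\qquad\mbox{so that}\qquad \CT\,e^{z_j+q_j/z_j}=I(q_j).
\]
The goal of this section is the following result.

\begin{prop}
\label{potential}
Assume that a neighborhood of the closure of $P(a_1,\dots,a_n)$ embeds symplectically into $P(b_1,\dots,b_n)$. Then there is a series with real coefficients
\[
W=z_1+\dots+z_n+\sum_{d\in\Z^n_{\ge0}\setminus\{0\}}\ \sum_{v\in\Z^n}W_{d,v}\,q^dz^v
\]
such that:
\begin{enumerate}
\item[(i)] $W_{d,v}=0$ unless $2\tot{d}+\tot{v}\le1$ and $a\cdot v^-\le b\cdot d$;
\item[(ii)] $\CT\,e^W=I(q_1)\cdots I(q_n)$.
\end{enumerate}
\end{prop}

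Condition (i) leaves finitely many $v$ for each $d$, so every coefficient of $e^W$ is a finite sum.

Choose $\delta>0$ such that the embedding $\phi$ is defined on the closed polydisk with areas $a_j+4\delta$. After composing with a compactly supported Hamiltonian diffeomorphism of $P(b)$, we may assume that $\phi$ is the identity near the origin. Choose $0<\epsilon<\delta$ so small that $\phi$ is the identity near the torus
\[
L=\{\pi|\zeta_1|^2=\dots=\pi|\zeta_n|^2=\epsilon\}.
\]
We compactify $P(b)$ to the product $M$ of spheres of areas $b_1,\dots,b_n$, by adding divisors $D_1,\dots,D_n$ at infinity. A class $\beta\in H_2(M,L)$ is determined by the pair $(d,v)\in\Z^n\times\Z^n$, where $d_i=\beta\cdot D_i$ and $v=\partial\beta$. Its area and its Maslov index are
\[
\Omega(\beta)=b\cdot d+\epsilon\tot{v},\qquad \mathrm{mas}(\beta)=4\tot{d}+2\tot{v}.
\]
All our almost complex structures will be compatible with $\Omega$ and will agree with the product structure $J_0$ near the divisors. By positivity of intersections, holomorphic spheres and holomorphic disks with boundary on $L$ then have $d\ge0$.

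The size of the source enters through the next lemma. It is a version of Fukaya's trick, in which one almost complex structure is tamed by several forms.

\begin{lem}
\label{tame}
There is an almost complex structure $J_1$ such that the class of every $J_1$-holomorphic disk with boundary on $L$ satisfies
\begin{equation}
\label{support}
a\cdot v^-\le b\cdot d+\epsilon\tot{v}.
\end{equation}
\end{lem}

\begin{proof}
On the image of $\phi$ we use the action-angle coordinates $\mu_j=\pi|\zeta_j|^2$ and $\vartheta_j\in\R/\Z$ of the source. Choose smooth functions $f_j$ with compact support in $(0,a_j+2\delta)$ such that $f_j(\epsilon)=a_j$ and $f_j'>-1$. Choose cut-off functions $0\le\chi_j\le1$ which equal $1$ on $[0,a_j+3\delta]$ and vanish near $a_j+4\delta$. For each subset $S\subset\{1,\dots,n\}$, the closed form
\[
\Omega_S=\Omega+\sum_{j\in S}d\Bigl(f_j(\mu_j)\prod_{l\ne j}\chi_l(\mu_l)\,d\vartheta_j\Bigr)=\sum_{j,l}A_{jl}\,d\mu_l\wedge d\vartheta_j
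\]
extends by $\Omega$ to all of $M$. The diagonal entries $A_{jj}$ have a positive lower bound. An off-diagonal entry $A_{jl}$ is bounded, and it vanishes unless $\mu_j\in\mathrm{supp}\,f_j$ and $\mu_l\ge a_l+3\delta$.

Define $J_1$ on the image of $\phi$ by $J_1\partial_{\mu_j}=h_j(\mu_j)\partial_{\vartheta_j}$. Here $h_j>0$ has the standard value $1/(4\pi\mu_j)$ for $\mu_j\le a_j+2\delta$, and is a large constant for $\mu_j\ge a_j+3\delta$. Extend $J_1$ to $M$. For $X=\sum_j(x_jh_j^{-1/2}\partial_{\mu_j}+y_jh_j^{1/2}\partial_{\vartheta_j})$ we have
\[
\Omega_S(X,J_1X)=\sum_{j,l}A_{jl}\sqrt{h_j/h_l}\,(x_jx_l+y_jy_l).
\]
If the constant is large enough, the diagonal terms dominate for every $S$. So $\Omega_S$ is non-negative on $J_1$-complex lines. By Stokes' theorem, its integral over a disk of class $\beta$ is $\Omega(\beta)+\sum_{j\in S}a_jv_j$. The choice $S=\{j\mid v_j<0\}$ gives (\ref{support}).
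\end{proof}

Spheres satisfy (\ref{support}) trivially, and this inequality is preserved under sums of classes.

\medskip

We now state the two results that we borrow. Write $H^*(L;\R)=\R[\theta_1,\dots,\theta_n]$, where the $\theta_j=[d\vartheta_j]$ are anticommuting variables of degree $1$. Let $\mathfrak g$ be the differential graded Lie algebra of Hochschild cochains of this graded algebra which are cyclic for the Poincar\'e pairing. We take the direct product over all arities, including zero. Degrees are normalized so that Maurer--Cartan elements have degree $2$ and generators of gauge flows have degree $1$.

Let $G\subset H_2(M,L)$ be a monoid whose non-zero elements have positive area, with only finitely many below any given area. For a graded vector space $X$, we denote by $X[G]$ the space of formal sums
\[
x=\sum_{\beta=(d,v)\in G\setminus\{0\}}x_\beta\,q^dz^v,\qquad x_\beta\in X,
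\]
where $q^dz^v$ has degree $\mathrm{mas}(\beta)$. By Gromov compactness, the monoid $G_J$ generated by the $J$-holomorphic disks and spheres is of this kind. So is the monoid generated by all the $G_{J_t}$ along a compact path $J_t$.

\medskip

\noindent{\sc Fukaya's theorem} \cite[Sections 10--13]{fuk10}. {\em The contributions of the $J$-holomorphic disks to the cyclic $A_\infty$ structure on $H^*(L;\R)$ form a Maurer--Cartan element $\mathfrak m^J\in\mathfrak g[G_J]$. It satisfies the divisor axiom
\begin{equation}
\label{divisor}
[x_\beta,\theta_j]=v_j\,x_\beta\qquad\mbox{for all } j \mbox{ and } \beta=(d,v).
\end{equation}
If $J_t$ is a path and $G$ is generated by the $G_{J_t}$, then $\mathfrak m^{J_0}$ and $\mathfrak m^{J_1}$ are joined by a gauge flow (a pseudo-isotopy) inside the subalgebra of $\mathfrak g[G]$ defined by (\ref{divisor}).}

\medskip

The bracket in (\ref{divisor}) inserts $\theta_j$ in all possible positions. We pass from forms to cohomology with a flat metric on $L$, so that the term of class zero is exactly the wedge product. For pseudo-isotopies on cohomology, see also \cite[Section 7]{yua20} and \cite[Theorem 12.11]{afooo26}.

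Next, let $\mathfrak t=\R[\theta][[\xi_1,\dots,\xi_n]][u]$, where $\xi_j=\partial/\partial\theta_j$ has degree $0$ and $u$ has degree $2$. We equip it with the Schouten bracket and with the differential $u\Delta$, where $\Delta=\sum_j\partial_{\xi_j}\partial_{\theta_j}$ is the divergence.

\medskip

\noindent{\sc Cyclic formality} \cite{wc12}. {\em There is an $L_\infty$ quasi-isomorphism $\mathcal U:\mathfrak t\to\mathfrak g$. The arity zero part of $\mathcal U_1(x)$ is $x|_{\xi=u=0}$. On $\R[\theta]$, the map $\mathcal U_1$ is the identity and the higher components of $\mathcal U$ vanish.}

\medskip

This is stated in \cite{wc12} for even coordinates; for the use of odd ones compare \cite{tu19}. Let us explain why parity does not matter. The morphism is a sum over graphs, and its cyclicity and the $L_\infty$ relations are identities between graph weights. They therefore hold for odd coordinates, with Koszul signs.

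To see that $\mathcal U_1$ is still a quasi-isomorphism, filter by the degree in the coordinates. This reduces the claim to operators with constant coefficients. Those complexes are polynomial functors of the space $N$ of constant vector fields, so by Schur--Weyl duality it suffices to treat even $N$. Both sides then have cohomology $\bigoplus_{j,m}u^j\bigwedge^mN$, the cyclic side by Connes' exact sequence. The map is non-zero on each of these irreducible summands, because for $\dim N=m$ the element $u^j\partial_1\wedge\dots\wedge\partial_m$ has a non-zero class in the source of the quasi-isomorphism of \cite{wc12}.

\begin{proof}[Proof of Proposition \ref{potential}]
We first turn the divisor axiom into a differential. Introduce anticommuting variables $\eta_1,\dots,\eta_n$ of degree $1$. The element $\Theta=\sum_j\eta_j\theta_j$ is a Maurer--Cartan element of both $\mathfrak t\otimes\R[\eta]$ and $\mathfrak g\otimes\R[\eta]$, and $\mathcal U$ sends $\Theta$ to $\Theta$. Let $\hat{\mathfrak t}[G]$ and $\hat{\mathfrak g}[G]$ be the Lie algebras $(\mathfrak t\otimes\R[\eta])[G]$ and $(\mathfrak g\otimes\R[\eta])[G]$, where on the summand of class $(d,v)$ we add to the differential the operator
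\[
x\mapsto\sum_jv_j\eta_jx+[\Theta,x]=\sum_j\eta_j\bigl(v_jx-[x,\theta_j]\bigr).
\]
Twisting $\mathcal U$ by $\Theta$ gives an $L_\infty$ morphism $\hat{\mathfrak t}[G]\to\hat{\mathfrak g}[G]$ which respects the grading by $G$. It is a quasi-isomorphism on each summand, as one sees by filtering by the degree in $\eta$. The elements of $\mathfrak g[G]$ satisfying (\ref{divisor}) form a differential graded subalgebra of $\hat{\mathfrak g}[G]$.

On $\hat{\mathfrak t}[G]$ the added operator is $\sum_j\eta_j(v_j-\partial_{\xi_j})$. Set $\mathfrak h=\R[\theta,u]$. By the formal Poincar\'e lemma, the map
\[
\mathfrak h[G]\to\hat{\mathfrak t}[G],\qquad x\,q^dz^v\mapsto e^{v\cdot\xi}x\,q^dz^v,
\]
identifies $\mathfrak h[G]$ with a quasi-isomorphic subalgebra. Its bracket and differential are those of $\mathfrak t$, with $\partial_{\xi_j}$ replaced by $z_j\partial_{z_j}$.

All these Lie algebras are pronilpotent for the area filtration. So the two quasi-isomorphisms induce bijections between gauge classes of Maurer--Cartan elements \cite{dr15}, and these bijections commute with enlarging $G$. Join $J_0$ to the structure $J_1$ of Lemma \ref{tame} by a path $J_t$, and let $G$ be the monoid of this path. Fukaya's theorem gives Maurer--Cartan elements
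\[
\gamma^0\in\mathfrak h[G_{J_0}],\qquad\gamma^1\in\mathfrak h[G_{J_1}],
\]
which are joined in $\mathfrak h[G]$ by a gauge flow $\partial_t\gamma^t=u\Delta\lambda+[\gamma^t,\lambda]$, with $\lambda$ of degree $1$.

Let $W^t$ be the part of $\gamma^t$ which does not contain $\theta$. Since $\gamma^t$ has degree $2$ and only non-negative powers of $u$ occur, the classes in $W^t$ have Maslov index at most $2$. Moreover, $\gamma^t$ is even in $\theta$ and $\lambda$ is odd. If $\sum_j\lambda_j\theta_j$ is the linear part of $\lambda$, the flow equation therefore gives
\[
\partial_tW^t=\sum_j\bigl(u\,z_j\partial_{z_j}\lambda_j\pm\lambda_j\,z_j\partial_{z_j}W^t\bigr),
\]
with a sign that depends only on conventions. Set $u=\pm1$ accordingly. Then
\[
\partial_te^{W^t}=\pm\sum_jz_j\partial_{z_j}\bigl(\lambda_je^{W^t}\bigr),
\]
so $\CT\,e^{W^t}$ does not depend on $t$. The non-zero classes in $G$ with $d=0$ have positive area, hence Maslov index at least $2$, and cannot occur in $\lambda$. So $W^t|_{q=0}$ does not depend on $t$ either.

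The monoid $G_{J_0}$ is generated by the $2n$ classes of Maslov index $2$ which correspond to the monomials $z_j$ and $q_j/z_j$. Each has one regular disk through every point of $L$, which counts as $+1$ for the standard spin structure \cite{co06}. These classes are indecomposable in $G_{J_0}$, so their coefficients in $W^0$ equal these counts. The other non-zero classes of $G_{J_0}$ have Maslov index at least $4$. Hence $W^0=\sum_j(z_j+q_j/z_j)$.

It follows that $W=W^1$ has the required form and satisfies (ii). Its classes satisfy $2\tot{d}+\tot{v}\le1$ and (\ref{support}). When $d\ne0$, the first inequality gives $\tot{v}<0$, and (i) follows.
\end{proof}

\section{Bessel functions}

The rest of the proof is elementary. It uses two facts about functions of one variable.

For a polynomial $R\in\C[x]$ with $R(0)=0$, consider the entire function
\[
e_R(y)=\frac1{2\pi i}\oint_{|x|=1}e^{y(1/x+R(x))}\,\frac{dx}x .
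\]
It is obtained from $e^{yR(x)}$ by replacing each $x^m$ with $y^m/m!$. In particular, $e_R(y)=1+O(y^2)$, and $e_R(y)=I(Qy^2)$ when $R=Qx$.

\begin{lem}
\label{product}
Let $r\in\C$, and let $R_1,\dots,R_p$ be polynomials vanishing at $0$, at most one of which has degree larger than $1$. Set $F(y)=e^{ry}\prod_je_{R_j}(y)$.

If $F=1$, then $r$ and all the $R_j$ vanish. If $F(y)=I(y^2)$, then $r=0$, one of the $R_j$ equals $x$, and the others vanish.
\end{lem}

\begin{proof}
The coefficient of $y$ gives $r=0$. The coefficient of $y^{m+1}$ in $e_R$ is the coefficient of $x^m$ in $R$ divided by $m!$, plus a polynomial in the lower coefficients of $R$. So $e_R$ determines $R$. This proves the lemma when at most one of the $R_j$ is non-zero.

Suppose that at least two are non-zero. Then one of them is $Qx$ with $Q\ne0$. Hence $F$ has zeros, so $F(y)=I(y^2)$, and every zero of $I(Qy^2)$ is a zero of $I(y^2)$. Now $I(-y^2/4)$ is the Bessel function of the first kind of order zero. Its zeros are real, and the positive ones satisfy
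\[
j_m=\omega_m+\frac1{8\omega_m}+O(m^{-3}),\qquad\omega_m=\Bigl(m-\frac14\Bigr)\pi,
\]
see \cite[Chapter 15]{wat44}. Thus $Q=\alpha^{-2}$ with $\alpha>0$, and for every $m$ there is an $m'$ with $\alpha j_m=j_{m'}$.

Differences of consecutive zeros show that $\alpha$ is an integer. Then $\alpha\omega_m-\omega_{m'}$ lies in $\frac\pi4\Z$ and tends to zero, so it vanishes for large $m$. The next term of the expansion gives $\alpha=1/\alpha$, that is $Q=1$. So the product of the remaining factors of $F$ is $1$. It has no zeros, so no remaining $R_j$ has degree $1$. At most one of them is then non-zero, and by the first paragraph it vanishes too. This is a contradiction.
\end{proof}

Let $\Lambda$ be the Novikov field of series $\sum_ic_iT^{\lambda_i}$, with $c_i\in\C$ and $\lambda_i\to+\infty$. Its valuation $\nu$ is the lowest exponent. Recall that a sum in $\Lambda$ converges, in any order, as soon as the valuations of its terms tend to $+\infty$.

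For $f\in\C[w,w^{-1}]$, let $\mathcal B(f)\in\C[[h^{-1}]]$ be the constant term in $w$ of $f\,e^{(w+1/w)/h}$. Let $\mathcal L(f)\in\C[[h]]$ be the asymptotic expansion, as $h\uparrow0$, of
\[
\int_0^\infty f\,e^{(w+1/w)/h}\,\frac{dw}w\ \Big/\int_0^\infty e^{(w+1/w)/h}\,\frac{dw}w .
\]
We apply $\mathcal B$ and $\mathcal L$ termwise to series
\begin{equation}
\label{tate}
H=\sum_{i,m\in\Z}H_{i,m}w^ih^m,\qquad H_{i,m}\in\Lambda,\qquad\nu(H_{i,m})\to+\infty.
\end{equation}
The coefficient of each power of $h$ in $\mathcal B(H)$ and $\mathcal L(H)$ is a convergent sum. The cumulants $K_r$ of $\mathcal L$ are the symmetric multilinear maps defined by the formal identity $\log\mathcal L(e^f)=\sum_{r\ge1}K_r(f,\dots,f)/r!$.

\begin{lem}
\label{laplace}
(i) If $H$ is as in (\ref{tate}) and $\mathcal B(H)=0$, then $\mathcal L(H)=0$.

(ii) The cumulant $K_r(w^{i_1},\dots,w^{i_r})$ lies in $h^{r-1}\C[[h]]$. It vanishes if $r\ge2$ and one of the exponents is zero.
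\end{lem}

\begin{proof}
(i) By integration by parts, both functionals vanish on $w^{i+1}-w^{i-1}+ihw^i$ for every integer $i$. Modulo these relations, each $w^i$ is a combination of $1$ and $w^{-1}$ with coefficients in $\C[h]$. Hence there are Laurent series $A_0(h)$ and $A_1(h)$, whose coefficients have valuations tending to $+\infty$, such that
\[
\mathcal B(H)=A_0\,\mathcal B(1)+A_1\,\mathcal B(w^{-1}),\qquad\mathcal L(H)=A_0+A_1\,\mathcal L(w^{-1}).
\]
Here $\mathcal B(1)=I_0(2/h)$ and $\mathcal B(w^{-1})=I_0'(2/h)$, where $I_0(y)=I(y^2/4)$. Suppose that $A_0$ and $A_1$ are not both zero. Their terms of lowest valuation then give a non-trivial linear relation between $I_0$ and $I_0'$, whose coefficients are complex Laurent polynomials. This is impossible, because $I_0$ has infinitely many simple zeros.

(ii) Restrict the integrals to a compact neighborhood of the critical point $w=1$, which does not change their expansions. For small real $s=(s_1,\dots,s_r)$, Laplace's method gives an expansion
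\[
\log\int\exp\Bigl(\frac{w+1/w+\sum_ls_lw^{i_l}}h\Bigr)\frac{dw}w\ \sim\ \frac12\log|h|+\sum_{m\ge-1}C_m(s)h^m,
\]
which may be differentiated in $s$. The derivative $\partial_{s_1}\cdots\partial_{s_r}$ at $s=0$ is $h^{-r}K_r(w^{i_1},\dots,w^{i_r})$, and the first claim follows. If $i_l=0$, the variable $s_l$ only adds $s_l/h$ to the logarithm. This proves the second claim.
\end{proof}

\section{Non-squeezing}

In this section we consider numbers $a_1\le\dots\le a_n$ and $b_1<\dots<b_n$ which satisfy (\ref{slack}) and $b_k<a_k$. We shall show that a series $W$ as in Proposition \ref{potential} cannot exist. Set $\sigma_0=0$ and $\sigma_i=b_i/2$. Since $b_k<a_k$, the inequality (\ref{slack}) also holds for $s=k$. Thus
\begin{equation}
\label{slack2}
a_1+\dots+a_s>b_1+\dots+b_{s-1}+\sigma_s\qquad\mbox{for } s=1,\dots,k.
\end{equation}

We work with series $F=\sum F_{v,m}z^v\hbar^m$ over $\Lambda$, in some of the variables $z_j$ and one further variable $\hbar$. The \emph{$t$-weight} of a term is $\nu(F_{v,m})+t(\tot{v}+m)$. We say that $F$ \emph{converges at $t$} if these weights tend to $+\infty$, and then $\nu_t(F)$ denotes their minimum. On an open interval of convergence, $\nu_t(F)$ is a concave, hence continuous, function of $t$. If $\nu_t(F)>t$, then $e^{F/\hbar}$ converges at $t$, and its coefficients do not depend on the choice of such a $t$.

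Let $E$ be the $\Lambda[\hbar^{\pm1}]$-linear operator which acts termwise by
\[
E(z^v)=\prod_j\frac{\hbar^{v_j}}{(-v_j)!}\quad\mbox{if } v\le0,\qquad E(z^v)=0\quad\mbox{otherwise}.
\]
It does not decrease weights. Formally, $E(F)=\CT\bigl(e^{\sum z_j/\hbar}F\bigr)$. Finally, set
\[
\Pi_s=\prod_{i=s+1}^nI(T^{b_i}/\hbar^2),
\]
a series which converges at every $t<\sigma_{s+1}$ (and is $1$ when $s=n$).

We now describe what is left of $W$ when $s$ of its variables have been removed. An \emph{$s$-model} consists of a set $S\subset\{1,\dots,n\}$ with $n-s$ elements and a series $V=\sum_{m\ge0}\sum_{v\in\Z^S}V_{v,m}z^v\hbar^m$. We set
\[
\ell=\sum_{i\le s}b_i-\sum_{j\notin S}a_j,\qquad c_j=a_j-\ell\quad(j\in S),\qquad p=\tot{v^+}+m,
\]
and we require that:
\begin{enumerate}
\item[(a)] $a_j\le b_s$ for every $j\notin S$;
\item[(b)] $\nu(V_{v,m})\ge c\cdot v^--\sigma_s(p-1)$ when $p\ge1$;
\item[(c)] $\nu(V_{v,m})\ge c\cdot v^-+\ell$ when $p=0$ and $v\ne0$;
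\item[(d)] for all $t>\sigma_s$ close enough to $\sigma_s$, the series $V$ converges at $t$, $\nu_t(V)>t$, and $E(e^{V/\hbar})=\Pi_s$.
\end{enumerate}

\begin{lem}
\label{step}
Let $1\le s\le k$. If there is an $(s-1)$-model, then there is an $s$-model.
\end{lem}

\begin{proof}
Let $(S,V)$ be an $(s-1)$-model, with constants $\ell$ and $c_j$. Write $\rho=\sigma_{s-1}$ and $\sigma=\sigma_s$. We claim that
\begin{equation}
\label{room}
c_j>\sigma\qquad\mbox{and}\qquad c_j+c_l+\ell>3\sigma\qquad\mbox{for all } j\in S \mbox{ and } l\in S\setminus\{j\}.
\end{equation}
Indeed, $c_j\ge\sum_{i\le s}a_i-\sum_{i<s}b_i$, so the first inequality follows from (\ref{slack2}). Similarly, $c_j+c_l+\ell\ge\sum_{i\le s+1}a_i-\sum_{i<s}b_i$. For $s<k$, this exceeds $b_s+\sigma_{s+1}>3\sigma$ by (\ref{slack2}). For $s=k$, it exceeds $\sigma+a_{k+1}>3\sigma$, because $a_{k+1}>b_k$.

\medskip

\noindent\emph{Step 1: the leading term.} By (b) and (c), the $t$-weight of a non-constant term of $V$ is at least
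\begin{align}
\label{weight1}
&\textstyle t+(t-\rho)(p-1)+\sum_j(c_j-t)v_j^-&&\mbox{if } p\ge1,\\
\label{weight2}
&\textstyle\ell+\sum_j(c_j-t)v_j^-&&\mbox{if } p=0.
\end{align}
So $V$ converges on the interval $(\rho,\min_jc_j)$, which contains $\sigma$. The same estimates give convergence when the variables are assigned different weights from this interval.

On this interval every term with $p\ge1$ has $t$-weight larger than $t$. This follows from (\ref{weight1}), except for the multiples of $z_j$ and of $\hbar$. The coefficients of those have positive valuation by (d).

Let $\tau\in(\rho,\sigma]$ be maximal such that $\nu_t(V)>t$ for all $t\in(\rho,\tau)$. Then $\nu_\tau(V)\ge\tau$, with equality if $\tau<\sigma$. Since the terms of weight $\tau$ have $p=0$, there is a complex polynomial $R$ such that
\[
V=T^\tau R(x)+(\mbox{terms of $\tau$-weight larger than }\tau),\qquad x_j=T^\tau/z_j.
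\]
By (\ref{weight2}) and (\ref{room}), a monomial divisible by $x_jx_l$ with $j\ne l$ has weight at least $\ell+c_j+c_l-2\tau>\tau$, so it does not occur in $R$. If $R$ has degree at least $2$ in $x_j$, then $\ell+2c_j\le3\tau$. By (\ref{room}) this happens for at most one $j$. Thus $R=r+\sum_jR_j(x_j)$, with $r$ and the $R_j$ as in Lemma \ref{product}.

Expand the left-hand side of $E(e^{V/\hbar})=\Pi_{s-1}$ into products of terms of $V/\hbar$. All these products have non-negative $\tau$-weight. Comparing the parts of weight zero, with $y=T^\tau/\hbar$, we find
\[
e^{ry}\prod_je_{R_j}(y)=\begin{cases}1&\mbox{if }\tau<\sigma,\\ I(y^2)&\mbox{if }\tau=\sigma.\end{cases}
\]
In the first case Lemma \ref{product} gives $R=0$, which contradicts $\nu_\tau(V)=\tau$. So $\tau=\sigma$, and $R=x_{j_0}$ for some $j_0\in S$. In other words,
\[
V=\frac{T^{2\sigma}}{z_{j_0}}+U,\qquad\nu_\sigma(U)>\sigma.
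\]
Applying (c) to the coefficient of $1/z_{j_0}$, we get $2\sigma\ge c_{j_0}+\ell=a_{j_0}$. Therefore $S'=S\setminus\{j_0\}$ satisfies (a). With $\kappa=2\sigma-a_{j_0}\ge0$, its constants are $\ell'=\ell+\kappa$ and $c_j'=c_j-\kappa$. By (\ref{room}),
\begin{equation}
\label{newroom}
\ell'=2\sigma-c_{j_0}<\sigma,\qquad c'_j=c_j+c_{j_0}+\ell-2\sigma>\sigma .
\end{equation}

\medskip

\noindent\emph{Step 2: removing a variable.} Substitute $z_{j_0}=T^\sigma w$ and $\hbar=T^\sigma h$, and let $E'$ be the operator $E$ in the variables indexed by $S'$. The series
\[
H=E'(e^{U/\hbar})-\Pi_s
\]
converges at $\sigma$, so it has the form (\ref{tate}). Computing at weights $t$ slightly smaller than $\sigma$, we have
\[
\mathcal B\bigl(E'(e^{U/\hbar})\bigr)=E(e^{V/\hbar})=\Pi_{s-1}=\mathcal B(1)\,\Pi_s .
\]
So $\mathcal B(H)=0$, and Lemma \ref{laplace} (i) gives $E'\bigl(\mathcal L(e^{U/\hbar})\bigr)=\Pi_s$. Define
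\begin{equation}
\label{newV}
V'=\hbar\log\mathcal L(e^{U/\hbar})=\sum_{r\ge1}\frac{\hbar^{1-r}}{r!}K_r(U,\dots,U).
\end{equation}
To see that this converges, give weight $\sigma$ to $z_{j_0}$, and a slightly larger weight $t$ to $\hbar$ and to the other variables. By continuity, $U/\hbar$ still has positive weight. The operator $\mathcal L$ does not decrease weights, since $w$ has weight zero and $h$ has positive weight. Hence $V'$ converges at $t$, $\nu_t(V')>t$, and $E'(e^{V'/\hbar})=\Pi_s$. This is (d).

\medskip

\noindent\emph{Step 3: the estimates.} Write a term of $U$ as $Cz_{j_0}^iz^v\hbar^m$, with $C\in\Lambda$ and $v\in\Z^{S'}$. Put $p=\tot{v^+}+m$. We call the term \emph{inert} if $i=0$, $p=0$ and $v\ne0$. By Lemma \ref{laplace} (ii), an inert term contributes to (\ref{newV}) only for $r=1$, and its contribution is the term itself. It satisfies the new bound (c), because $c\cdot v^-+\ell\ge c'\cdot v^-+\ell'$.

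Every other term satisfies
\begin{equation}
\label{vertex}
\nu(C)+\sigma i\ge c'\cdot v^--\sigma(p-1).
\end{equation}
There are three cases to check.
\begin{itemize}
\item If $p+i^+\ge1$, then (b) gives $\nu(C)\ge c\cdot v^-+c_{j_0}i^--\rho(p+i^+-1)$. We conclude by $c\ge c'$ and $\rho<\sigma<c_{j_0}$.
\item If $p=0$ and $v=0$, then (\ref{vertex}) follows from $\nu_\sigma(U)>\sigma$.
\item If $p=0$, $v\ne0$ and $i<0$, then (c) gives
\[
\nu(C)+\sigma i\ge c\cdot v^-+\ell+c_{j_0}-\sigma=c\cdot v^--\kappa+\sigma\ge c'\cdot v^-+\sigma.
\]
\end{itemize}

Now take $r$ terms which are not inert, indexed by $\alpha=1,\dots,r$. By Lemma \ref{laplace} (ii), their contribution to (\ref{newV}) is a sum over $g\ge0$ of complex multiples of
\[
T^{\sigma(1-r-g)}\,\hbar^g\prod_\alpha C_\alpha T^{\sigma i_\alpha}z^{v_\alpha}\hbar^{m_\alpha}.
\]
This is a multiple of $z^v\hbar^m$, where $v=\sum_\alpha v_\alpha$ and $m=g+\sum_\alpha m_\alpha\ge0$. Put $p=\tot{v^+}+m$. There is a vector $o\ge0$ such that $\sum_\alpha v_\alpha^\pm=v^\pm+o$. By (\ref{vertex}), the valuation of the coefficient is at least
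\[
\sum_\alpha c'\cdot v_\alpha^--\sigma\Bigl(\sum_\alpha p_\alpha+g-1\Bigr)=c'\cdot v^--\sigma(p-1)+\sum_j(c'_j-\sigma)o_j .
\]
By (\ref{newroom}), the last sum is non-negative. This proves (b) for $V'$. For $p=0$ it also proves (c), because $\sigma>\ell'$. So $(S',V')$ is an $s$-model.
\end{proof}

The main result now follows by induction.

\setcounter{thm}{0}

\begin{thm}
Let $1\le k\le n$, and assume that $P(a_1,\dots,a_n)$ embeds symplectically into $P(b_1,\dots,b_k)\times\C^{n-k}$. If (\ref{slack}) holds, then $b_k\ge a_k$.
\end{thm}

\begin{proof}
Suppose that $b_k<a_k$. This inequality and (\ref{slack}) are open conditions. After shrinking the $a_j$ and enlarging the $b_i$ slightly, we may assume that $b_1<\dots<b_k$ and that the embedding is defined on a compact neighborhood of the closure of $P(a)$. Its image then lies in $P(b_1,\dots,b_n)$ for suitable $b_k<b_{k+1}<\dots<b_n$.

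Let $W$ be given by Proposition \ref{potential}, and set
\[
V=\sum_{d\ne0}\sum_vW_{d,v}\,T^{b\cdot d}\,z^v\,\hbar^{1-2\tot{d}-\tot{v}}.
\]
We claim that $V$ is a $0$-model, with $S=\{1,\dots,n\}$, $\ell=0$ and $c=a$. By property (i) of $W$, the powers of $\hbar$ are non-negative and (b) and (c) hold. The term indexed by $(d,v)$ has $t$-weight $t+\sum_id_i(b_i-2t)$. So for $t<\sigma_1$ the series converges and $\nu_t(V)>t$. The identity $E(e^{V/\hbar})=\Pi_0$ is property (ii), after the substitution $z_j\mapsto z_j/\hbar$, $q_i\mapsto T^{b_i}/\hbar^2$.

By Lemma \ref{step} there is a $k$-model. By (a), there are then $k$ indices $j$ with $a_j\le b_k<a_k$. This is impossible, since the $a_j$ are non-decreasing.
\end{proof}

\section{Squeezing beyond the threshold}

We use Guth's construction in the sharp form given in \cite[Theorem 1.6]{hk14}: for all $A>0$ and $\delta>0$, there is a symplectic embedding
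\begin{equation}
\label{guth}
P(1)\times P(A,A)\hookrightarrow P(2+\delta,2+\delta)\times\C .
\end{equation}

\begin{thm}
Let $1\le s<k<n$ and $\delta>0$. There are symplectic embeddings of polydisks $P(a_1,\dots,a_n)$ into $P(b_1,\dots,b_k)\times\C^{n-k}$ with $b_k/a_k$ arbitrarily small, such that (\ref{slack}) holds at every index other than $s$, and $\sum_{i\le s}(b_i-a_i)<(1/2+\delta)b_s$.
\end{thm}

\begin{proof}
We may assume that $\delta<1$. For $A\ge4$, set
\[
a_i=\begin{cases}1&i\le s,\\4&s<i<k,\\A&i\ge k,\end{cases}\qquad\qquad
b_i=\begin{cases}1&i<s,\\2+\delta&i=s,\\4&s<i\le k.\end{cases}
\]
Apply (\ref{guth}) to the factors with indices $s$, $k$ and $k+1$, and the identity to the others. This gives the required embedding, with $b_k/a_k=4/A$. The left-hand side of (\ref{slack}) is $0$ at the indices smaller than $s$, and it is $1+\delta<2$ at the indices from $s$ to $k-1$. Finally, $1+\delta<(1/2+\delta)(2+\delta)$.
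\end{proof}

\section{Remarks on volumes and distances}

\begin{proof}[Proof of Corollary \ref{volumes}]
Let $m\le k$, and assume inductively that $b_i\ge a_i$ for all $i<m$. For every $s<m$ we have
\[
\frac1{b_s}\sum_{i\le s}(b_i-a_i)\le\sum_{i\le s}\Bigl(1-\frac{a_i}{b_i}\Bigr)\le\log\frac{b_1\cdots b_s}{a_1\cdots a_s}<\frac12 .
\]
Theorem 1, with $m$ in place of $k$, gives $b_m\ge a_m$. In the examples of the previous section, the volume ratios in real dimension less than $2k$ are at most $2+\delta$, while the ratio in dimension $2k$ tends to zero. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{distance}]
Inclusions show that the distance is at most $\max_i|\log(a_i/b_i)|$. Conversely, assume that $P(a)$ embeds into $P(\lambda b)$ and $P(b)$ into $P(\lambda a)$, with $1\le\lambda<e^{1/(4n)}$. Assume inductively that $|\log(a_i/b_i)|\le\log\lambda$ for $i<k$. For both embeddings, the ratios of the products of the first $s<k$ areas are then at most $\lambda^{2s}<\sqrt e$. Corollary \ref{volumes} gives $a_k\le\lambda b_k$ and $b_k\le\lambda a_k$, which completes the induction.
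\end{proof}

Two questions remain open. First, the best constant in Corollary \ref{volumes} lies between $\sqrt e$ and $2$, and we have not determined it. Second, although the constant in (\ref{slack}) is optimal, Theorem 1 does not classify all embeddings of polydisks. When several factors have almost the same size, (\ref{slack}) limits their total spare room, whereas (\ref{guth}) needs one factor to be doubled. We do not know whether $b_k\ge a_k$ holds whenever $a_1=\dots=a_{k-1}=1$ and $b_{k-1}<2$. Proposition \ref{potential} still applies in that case, but the leading polynomial in Step 1 need no longer split into polynomials of one variable.

\end{document}
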